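\documentclass[10pt,oneside,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\br}[1]{\langle #1\rangle}

\begin{document}

\title[Absolute continuity without separation]{Absolute continuity of self-similar measures without separation or spectral gap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a self-similar measure on $\R^d$ has a density in $L^2$ whenever its rotations generate an irreducible group that is not virtually solvable and its contraction ratios are close enough to $1$. No spectral gap, algebraicity or separation is assumed. For such rotations, this removes the spectral gap from the absolute continuity theorem of Lindenstrauss--Varj\'u and the separation rate from the criterion of Kittle--Kogler. In particular, in every dimension $d\geq 3$ absolute continuity holds on a non-empty open set of parameters, with rotations, ratios, translations and weights all free to vary.
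\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A self-similar measure with contraction ratios near $1$ is the law of a sum of many small increments, so one expects it to have a density. The known theorems of this kind either discard an exceptional set of parameters or need a hypothesis that can at present be verified only by arithmetic means. We show that in dimension at least three both restrictions can be dropped. For instance, let $R_1$ and $R_2$ be the rotations of $\R^3$ about the first two coordinate axes by angles $\vartheta_1$ and $\vartheta_2$, and let
\begin{equation}\label{Example}
g_1(x)=\rho_1R_1x \quad\text{ and }\quad g_2(x)=\rho_2R_2x+(1,0,0).
\end{equation}
We prove that there is $\tilde\rho<1$ such that the self-similar measure of $\frac12\delta_{g_1}+\frac12\delta_{g_2}$ is absolutely continuous for \emph{all} real $\vartheta_1,\vartheta_2\in[\frac12,1]$ and \emph{all} real $\rho_1,\rho_2\in(\tilde\rho,1)$.

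Write the elements of $G=\mathrm{Sim}(\R^d)$ as $g(x)=\rho(g)U(g)x+b(g)$, with $\rho(g)>0$, $U(g)\in O(d)$ and $b(g)\in\R^d$. A probability measure $\mu=\sum_{i=1}^kp_i\delta_{g_i}$ on $G$ is \textbf{contracting} if $\rho(g_i)<1$ for all $i$. Its self-similar measure is the unique probability measure $\nu$ on $\R^d$ with $\nu=\sum_ip_ig_i\nu$. The Lyapunov exponent and the random walk entropy are
$$\chi_\mu=\sum_ip_i\log\rho(g_i)\quad\text{ and }\quad h_\mu=\inf_{n\geq1}\frac1nH(\mu^{*n}).$$
A subgroup of $O(d)$ is \textbf{irreducible} if it preserves no proper non-zero subspace.

Assume that the rotations $U(g_i)$ generate an irreducible group and that the $g_i$ have no common fixed point. Kittle and Kogler \cite[Conjecture 1.3]{KK} conjecture that $\nu$ is absolutely continuous if $h_\mu/|\chi_\mu|>d$. They prove it \cite[Theorem 1.4]{KK} under the condition
\begin{equation}\label{KKCondition}
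\frac{h_\mu}{|\chi_\mu|}>C\max\Big\{1,\log\frac{S_\mu}{h_\mu}\Big\}^2,
\end{equation}
where $S_\mu$ is the exponential rate at which distinct products of the $g_i$ approach each other and is assumed to be finite. For $d\geq3$ they also have a version with the separation rate of the rotations \cite[Theorem 1.14]{KK}. That rate is infinite for a residual set of rotations. Earlier, Lindenstrauss and Varj\'u \cite{LV} had treated ratios close to $1$ when the rotations generate a dense subgroup of $SO(d)$ with a spectral gap. Such a gap is known for matrices with algebraic entries \cite{BG,BdS}. It is open for general rotations, and even for almost every pair; see \cite{PS}.

Our result needs none of these hypotheses.

\begin{theorem}\label{MainTheorem}
Let $d\geq3$, $k\geq2$, $\eps\in(0,1)$ and $A\geq0$. Let $K\subset O(d)$ be a closed irreducible subgroup with non-abelian identity component, and let $\mathcal I\subset K^k$ be a compact set of tuples, each generating a dense subgroup of $K$. Then there is $c>0$ with the following property. Let $\mu=\sum_{i=1}^kp_i\delta_{g_i}$ be a contracting probability measure on $G$ without a common fixed point, with $(U(g_1),\ldots,U(g_k))\in\mathcal I$ and $p_i\geq\eps$ for all $i$. If
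$$|\chi_\mu|\leq c,$$
then $\nu$ is absolutely continuous with density in $L^2(\R^d)$. Moreover,
\begin{equation}\label{LogSobolev}
\int_{\R^d}|\widehat\nu(\xi)|^2\log^A(2+|\xi|)\,d\xi<\infty.
\end{equation}
\end{theorem}

A subgroup of $O(d)$ is virtually solvable exactly when its closure has abelian identity component. So Theorem~\ref{MainTheorem} applies to every tuple generating an irreducible group that is not virtually solvable, with $K$ the closure of that group. The condition $|\chi_\mu|\leq c$ holds if all ratios lie in $(e^{-c},1)$. Since $h_\mu\leq\log k$, it also holds if
$$\frac{h_\mu}{|\chi_\mu|}>C$$
with $C=c^{-1}\log k$. This is \eqref{KKCondition} with the separation rate deleted.

\begin{remark}
We do not reach the conjectured threshold $d$, and we do not treat measures that contract only on average. Under a spectral gap, \cite{LV} obtains differentiable densities, which is more than \eqref{LogSobolev}. Our proof needs rotations that are not virtually solvable. The corresponding statement for $d=1$ would include the absolute continuity of all Bernoulli convolutions with parameter near $1$, which is open.
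\end{remark}

\subsubsection*{\normalfont\textbf{Open sets of absolutely continuous measures}}

Since the constant $c$ is uniform on $\mathcal I$, the conclusion survives perturbation of every parameter. We know of no earlier open set of absolutely continuous self-similar measures, in any dimension.

\begin{corollary}\label{OpenCorollary}
Let $d\geq3$, let $U_1,\ldots,U_k$ generate a dense subgroup of $SO(d)$ and let $p$ be a probability vector with positive entries. There are $\tilde\rho<1$ and a neighbourhood $\mathcal O$ of $(p,U_1,\ldots,U_k)$ such that every self-similar measure with weights and rotations in $\mathcal O$ and ratios in $(\tilde\rho,1)$ is either a point mass or has a density in $L^2(\R^d)$.
\end{corollary}

\subsubsection*{\normalfont\textbf{Dimension $3$}}

Here the only irreducible rotation groups left out are the finite ones.

\begin{corollary}\label{ThreeCorollary}
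Let $U_1,\ldots,U_k$ generate an infinite irreducible subgroup of $O(3)$ and let $p_1,\ldots,p_k$ be positive weights. There is $\tilde\rho<1$ such that, for all $\rho_i\in(\tilde\rho,1)$ and $b_i\in\R^3$, the self-similar measure of the maps $x\mapsto\rho_iU_ix+b_i$ is either a point mass or has a density in $L^2(\R^3)$.
\end{corollary}

\subsubsection*{\normalfont\textbf{Discussion of other work}}

On the line, absolute continuity is known for typical parameters \cite{Sol,Shm,SSS} and for explicit algebraic ones \cite{Var19,KK}. The separation hypothesis in Hochman's dimension formula \cite{Hoc} was recently removed on the line \cite{OAIa,KKExact}, but full dimension does not give a density. Singular Bernoulli convolutions with non-Pisot parameter appear in \cite{OAIb}, and \cite{KKLp} shows that a self-similar density always lies in $L^p$ for some $p>1$. Jin and Sahlsten \cite{JS} use Varj\'u's weak spectral gap \cite{Var13} to treat arbitrary dense rotations; see also \cite{ARW}. Their results concern projections to a space whose dimension is smaller than that of the measure, and so do not apply to $\nu$ itself.

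Several of our ingredients come from earlier work. Turning entropy at fine scales into smoothing is the strategy of \cite{Hoc,Var19,KK}, and Breuillard's uniform Tits alternative \cite{Bre} supplies the entropy in \cite{HS,KK} as it does here. Moving to a nearby parameter at which approximate relations become exact is an idea used by Breuillard and Varj\'u \cite{BV}. Iterated commutators are the mechanism of the Solovay--Kitaev algorithm and of \cite{Dol,Var13}, and the standard polynomial is that of Amitsur and Levitzki \cite{AL}. What we add is a way to use an approximate relation far from its own scale.

\section{Main Result and Outline}

\subsection{Main Result}

Fix $d,k,\eps,K$ and $\mathcal I$ as in Theorem~\ref{MainTheorem} and write $\chi=|\chi_\mu|$. Conjugating by a translation, we may assume that $\nu$ has mean zero. The $b(g_i)$ are then not all zero, so after conjugating by a dilation we have
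\begin{equation}\label{Normalisation}
\sum_ip_ib(g_i)=0\quad\text{ and }\quad\sum_ip_i|b(g_i)|^2=\chi.
\end{equation}
We call $\mu$ \textbf{admissible} if it is contracting, has rotations in $\mathcal I$ and weights at least $\eps$, and satisfies \eqref{Normalisation}.

Put $B=2d+4$ and $\br x=(1+|x|^2)^{1/2}$. Fix a radial probability density $\omega$ such that $\widehat\omega$ is supported in the unit ball and
$$\omega\asymp\br x^{-B},\qquad|\nabla\omega|\ll\br x^{-B-1}.$$
One is obtained by convolving $\br x^{-B}$ with a non-negative radial Schwartz function whose Fourier transform is supported in the unit ball. For a positive function $\Phi$ let $\|F\|_\Phi^2=\int|F|^2/\Phi$. Define
$$\nu_t=\nu*N(0,e^{-2t}I)\quad\text{ and }\quad F_t=\partial_t\nu_t,$$
so that
\begin{equation}\label{FourierF}
\widehat F_t(\xi)=e^{-2t}|\xi|^2\exp(-e^{-2t}|\xi|^2/2)\,\widehat\nu(\xi).
\end{equation}

\begin{theorem}\label{MainResult}
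For every $A\geq1$ there are $C_0,\chi_0>0$ such that every admissible $\mu$ with $\chi\leq\chi_0$ satisfies $\|F_t\|_\omega\leq C_0(1+t)^{-A}$ for all $t\geq0$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{MainTheorem}]
Apply Theorem~\ref{MainResult} with exponent $A+1$. As $\omega$ is bounded, $\int_0^\infty(1+t)^A\|F_t\|_2^2\,dt$ is finite. By \eqref{FourierF} and Plancherel's theorem this gives \eqref{LogSobolev}, and in particular $\widehat\nu\in L^2$.
\end{proof}

\subsection{Outline}

The function $F_t$ is the part of $\nu$ at frequency $e^t$, and we think of $t$ as time. Self-similarity writes $F_t$ as an average of rescaled copies of the $F_{t'}$ with $t'<t$. We assume Theorem~\ref{MainResult} up to time $T$ and prove it up to time $T+1$.

\subsubsection*{\normalfont\textbf{Approximate relations}}
For every length $\ell$ we find many pairs of words $w,w^*$ such that $w^{-1}w^*$ is an isometry near the identity, whose rotation has size between $e^{-2s}$ and about $e^{-s}$. We know only that $\ell\ll s\leq\ell^{O(1)}$. In \cite{KK} a relation of size $e^{-s}$ is used to smooth at time $s$, and the method needs $s=O(\ell)$. Here a large ratio $s/\ell$ will be an advantage.

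\subsubsection*{\normalfont\textbf{From relations to almost invariance}}
The induction hypothesis provides a weighted $L^2$ norm for which the evolution is almost a contraction and small isometries are almost unitary. A time interval of length $s$ contains $Q=s/(\theta\ell)$ blocks of length $\theta\ell$, where $\theta$ is small because $\chi$ is. Each block can accommodate a word of length $\ell$. If the norm does not drop over the interval, some $F_t$ is invariant under $w^{-1}w^*$ and its conjugates, up to an error that is a negative power of $Q$. It is then almost invariant under their commutators. These have rotations of size about $e^{-js}$, for all $j$ up to a power of $Q$.

\subsubsection*{\normalfont\textbf{From almost invariance to decay}}
Choose $j$ so that $js$ is $O(s)$ below $t$, and transport the almost invariance back to a time slightly before $js$. The transported isometries act as translations by a huge number of wavelengths, which could be resonant. These translations depend linearly on the matrices of the intervening words. Summing with signs over the rearrangements of a few subwords cancels the huge part \emph{exactly}, by a polynomial identity for matrices. What remains is a translation by a fixed fraction of a wavelength, under which the function cannot be almost invariant.

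\subsubsection*{\normalfont\textbf{Conclusion of Proof}}
The norm therefore drops by a constant factor on each of $Q^{1/8}$ intervals. This beats any fixed power of $Q$, while time has only been multiplied by $O(Q^2)$. Repeating with larger $\ell$ gives decay faster than $T^{-A}$.

\subsection{Notation}

We write $X\ll Y$ or $X=O(Y)$ if $|X|\leq CY$, and $X\asymp Y$ if $X\ll Y\ll X$. Implied constants, and constants called $c$ or $C$, may depend on $d,k,\eps,K,\mathcal I$ and $A$. They never depend on $\mu$, or on the parameters $T$ and $\theta$ introduced later. Throughout, $\mu$ is admissible and $\chi$ is small in terms of these data and $\theta$. Matrices carry the operator norm.

Let $\lambda(g)=-\log\rho(g)$. Admissibility gives $0<\lambda(g_i)\leq\chi/\eps$ and $|b(g_i)|^2\leq\chi/\eps$. A word $w$ in the letters $1,\ldots,k$ also denotes the corresponding product of the $g_i$. Random letters are independent with law $(p_i)$, and $q_n$ is the word formed by the first $n$ of them. The word \textbf{stopped at level $L$} is the first $q_n$ with $\lambda(q_n)\geq L$. Similarities act on functions as on densities: $gF=\rho(g)^{-d}F\circ g^{-1}$.

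Let $K^0$ be the identity component of $K$ and $K'=[K^0,K^0]$. This is a non-trivial closed semisimple normal subgroup of $K$. Its Lie algebra is denoted $\fs$.

\subsection{Organisation}

Section~\ref{sec:prelim} contains a limit theorem and two algebraic lemmas. We construct the approximate relations in Section~\ref{sec:relations} and the norm in Section~\ref{sec:norm}. Section~\ref{sec:decay} shows that almost invariance forces decay, and Section~\ref{sec:conclusion} closes the induction. The corollaries are proved in Section~\ref{sec:examples}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Random Walks with Small Steps}

A closed subsemigroup of a compact group is a group. Since $\mathcal I$ is compact, it follows that for each $\delta>0$ the rotations of the words of length $O_\delta(1)$ are $\delta$-dense in $K$.

\begin{lemma}\label{SmallSteps}
The following properties hold.
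\begin{enumerate}[label=(\roman*)]
\item $\int e^{|x|}\,d\nu\ll1$, and $\E e^{|b(q_\tau)|}\ll1$ for every finite stopping time $\tau$.
\item Consider a sequence of admissible measures and integers $n$ with $\chi\to0$ and $n\chi\to a\in(0,\infty)$. Then $\lambda(q_n)\to a$ in probability, $b(q_n)\to N(0,\frac{1-e^{-2a}}{2d}I)$ in law, and $\nu\to N(0,\frac1{2d}I)$ weakly.
\item Let $O\subset G$ be an open set containing some $g$ with $\lambda(g)\in\{1,2\}$ and $U(g)\in K$. If $\chi$ is small in terms of $O$, then $\Prob(q_n\in O)\gg_O1$ for some $n\leq3/\chi$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We show by induction that $\E e^{y\cdot b(q_n)}\leq e^{3|y|^2}$ for $|y|\leq d$. After conditioning on the first letter, it suffices to check that $\E e^Y\leq1$, where
$$Y=y\cdot b(q_1)-3|y|^2(1-\rho(q_1)^2).$$
For small $\chi$ we have $|Y|\leq1$, $\E Y\leq-3|y|^2\chi$ and $\E Y^2\leq3|y|^2\chi$. Hence $\E e^Y\leq1+\E Y+\E Y^2\leq1$. It follows that $\E e^{|b(q_n)|}\ll1$. By \eqref{Normalisation}, $b(q_n)$ is a martingale, and it converges in law to $\nu$. Optional stopping and Fatou's lemma give (i).

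(ii) Kolmogorov's inequality shows that $\max_{j\leq n}|\lambda(q_j)-j\chi|\to0$ in probability. The martingale $b(q_j)$ has increments $O(\sqrt\chi)$, and its conditional covariances add up to
\begin{equation}\label{Covariance}
\chi\sum_{j<n}\rho(q_j)^2\,U(q_j)\Sigma U(q_j)^T,\qquad\Sigma=\chi^{-1}\sum_ip_ib(g_i)b(g_i)^T.
\end{equation}
Here $\Sigma$ has trace $1$. By strict convexity and irreducibility, the operator $\mathcal TX=\sum_ip_iU(g_i)XU(g_i)^T$ fixes no non-zero traceless symmetric matrix. By compactness, $\Sigma-I/d=X-\mathcal TX$ with $\|X\|\ll1$. The partial sums of $U(q_j)(\Sigma-I/d)U(q_j)^T$ are therefore within $O(1)$ of a martingale with bounded increments, so their maximum is $O(\sqrt n)$ in $L^2$. Summation by parts shows that \eqref{Covariance} tends to $\frac{1-e^{-2a}}{2d}I$ in probability, and the martingale central limit theorem applies. Finally, $\nu$ is the law of $q_nx$ with $x\sim\nu$ independent. Use (i) and let $a\to\infty$.

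(iii) Let $n'=\lfloor\lambda(g)/\chi\rfloor$. By (ii), with probability $\gg_O1$ the values $\lambda(q_{n'})$ and $b(q_{n'})$ are as close to those of $g$ as we require. Whatever $U(q_{n'})$ is, appending a suitable word of length $O_O(1)$ brings the rotation close to $U(g)$ and changes $\lambda$ and $b$ by $o(1)$. This word comes next with probability $\gg_O1$. Now pigeonhole on its length.
\end{proof}

\subsection{Commutators}

\begin{lemma}\label{Commutators}
There are $\delta_0,C>0$ such that the following holds. Let $\mathcal N\subset K$ be a finite $\delta_0$-dense set, let $\alpha\in\fs$ with $\|\alpha\|=e^{-\sigma}$, and let $1\leq j\leq\sigma/C$ be an integer. For $V\in\mathcal N$ let $\gamma_V$ be an isometry with $U(\gamma_V)=V^{-1}e^\alpha V$ and $|b(\gamma_V)|\leq1$. Then some product $h$ of at most $2j^2$ of the $\gamma_V^{\pm1}$ satisfies $U(h)\in K'$ and
$$\big|\log\|U(h)-I\|+j\sigma\big|\ll j,\qquad|b(h)|\leq e^{-(j-1)\sigma+O(j)}.$$
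\end{lemma}

\begin{proof}
Define a word $c_j$ in $j$ variables by $c_1(x)=x$ and $c_j=[c_{\lceil j/2\rceil},c_{\lfloor j/2\rfloor}]$, where the two entries use disjoint variables. Each variable occurs at most $2j$ times. Let $\Lambda_j$ be the iterated Lie bracket of the same shape.

If $x,y$ are isometries with $U(x)=I+X$ and $U(y)=I+Y$, then
\begin{align*}
U([x,y])-I&=(XY-YX)U(x)^{-1}U(y)^{-1},\\
b([x,y])&=(XY-YX)\,x^{-1}y^{-1}(0)+Xb(y)-Yb(x).
\end{align*}
Let $h=c_j(\gamma_{V_1},\ldots,\gamma_{V_j})$ and $\alpha_V=V^{-1}\alpha V$. Induction on $j$ gives $\|U(h)-I\|\leq2^{j-1}e^{-j\sigma}$, the stated bound on $b(h)$, and
$$\|U(h)-I-\Lambda_j(\alpha_{V_1},\ldots,\alpha_{V_j})\|\leq8^{j-1}e^{-(j+1)\sigma}.$$
It remains to choose the $V_i$ so that the bracket has norm at least $e^{-j\sigma-O(j)}$.

Let $\fs_1$ be a simple ideal of $\fs$ in which $\alpha$ has a component of norm $\gg\|\alpha\|$. The $K^0$-orbit of a non-zero element of $\fs_1$ spans $\fs_1$. So, by compactness and for small $\delta_0$, each unit vector of $\fs_1$ is a linear combination of the $\fs_1$-components of the $e^\sigma\alpha_V$, with coefficients of bounded $\ell^1$-norm. Now $\fs_1$ contains a copy of $\mathfrak{su}(2)$, with a basis satisfying $[e_1,e_2]=e_3$ and its cyclic permutations. By induction, each $e_i$ is up to sign a value of $\Lambda_j$ on such basis vectors. Expanding by multilinearity gives the required $V_i$.
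\end{proof}

We fix $\delta_0$ so small that, in addition, every $\delta_0$-dense set $\mathcal N\subset K$ satisfies
\begin{equation}\label{Spanning}
\max_{V\in\mathcal N}|\xi\cdot V^{-1}z|\gg|\xi||z|\qquad\text{for all }\xi,z\in\R^d.
\end{equation}
This is possible by irreducibility and compactness.

\subsection{A Polynomial Identity}

For $g\in G$ with $U(g)\in K$, define a linear map on $\fs\oplus\R^d$ by
$$\pi(g)(\alpha,\beta)=\big(U(g)^{-1}\alpha U(g),\ \rho(g)^{-1}U(g)^{-1}(\alpha b(g)+\beta)\big).$$
This is the pull-back of the vector field $x\mapsto\alpha x+\beta$ by $g$, so $\pi(gg')=\pi(g')\pi(g)$.

Let $\St_n(X_1,\ldots,X_n)=\sum_\varsigma\sgn(\varsigma)X_{\varsigma(1)}\cdots X_{\varsigma(n)}$ be the standard polynomial, the sum being over all permutations. Let $\mathcal A$ be the linear span of $K$ in the $d\times d$ matrices. As $\St_n$ is multilinear and alternating, it vanishes on $\mathcal A$ for $n>d^2$. Let $r\geq2$ be the least integer for which $\St_r$ vanishes on $\mathcal A$, and set
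$$\Pi(h_1,\ldots,h_r)=\sum_\varsigma\sgn(\varsigma)\,\pi(h_{\varsigma(1)}\cdots h_{\varsigma(r)})=\pm\St_r(\pi(h_1),\ldots,\pi(h_r)).$$
On the invariant subspace $0\oplus\R^d$, each $\pi(h_i)$ acts as an element of $\mathcal A$. Therefore
\begin{equation}\label{Cancellation}
\Pi(h_1,\ldots,h_r)(\alpha,\beta)\quad\text{does not depend on }\beta.
\end{equation}
The next lemma shows that the dependence on $\alpha$ survives.

\begin{lemma}\label{Survives}
Let $R\geq1$, let $\chi$ be small in terms of $R$, and let $\alpha\in\fs$. There are $n_1,\ldots,n_r\leq3/\chi$ such that, with probability $\gg_R1$, independent random words $w_i$ of lengths $n_i$ satisfy $|b(w_i)|\ll_R1$ and
$$R\|\alpha'\|+\|\alpha\|\leq|\beta'|\ll_R\|\alpha\|,\qquad\text{where }(\alpha',\beta')=\Pi(w_1,\ldots,w_r)(\alpha,0).$$
\end{lemma}

\begin{proof}
We may assume that $\|\alpha\|=1$. Let $G_1$ be the set of $g$ with $\lambda(g)\in\{1,2\}$ and $U(g)\in K$. Subtract the values of $\pi$ at two elements of $G_1$ with $b=0$ that differ only in $\lambda$, or at two elements that differ only in $b$. This shows that the span of $\pi(G_1)$ contains the maps
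$$P_X(\alpha,\beta)=(0,X\beta)\quad\text{ and }\quad P_{X,b}(\alpha,\beta)=(0,X\alpha b)\qquad(X\in\mathcal A,\ b\in\R^d).$$
Each $P_X$ kills $(\alpha,0)$, so
$$\St_r(P_{X_1},\ldots,P_{X_{r-1}},P_{X,b})(\alpha,0)=(0,\St_{r-1}(X_1,\ldots,X_{r-1})X\alpha b).$$
By minimality of $r$, we can make the matrix $\St_{r-1}(X_1,\ldots,X_{r-1})$ non-zero. By irreducibility, $X\alpha b$ can be any vector. So multilinearity gives $h_1,\ldots,h_r\in G_1$ for which $\beta'\neq0$.

Multiplying all the $b(h_i)$ by a common scalar multiplies $\beta'$ by that scalar, while always $\|\alpha'\|\leq r!$. We can thus arrange that $|\beta'|>Rr!+1$. This inequality persists on a neighbourhood of $(\alpha,h_1,\ldots,h_r)$. Cover the unit sphere of $\fs$ using finitely many such neighbourhoods and apply Lemma~\ref{SmallSteps}(iii).
\end{proof}

\section{Approximate Relations}\label{sec:relations}

\subsection{Entropy at Polynomial Depth}

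We quote two results. The first is a consequence of Breuillard's uniform Tits alternative \cite{Bre}; see \cite[Section 6.3]{HS} and \cite[Proposition 8.1]{KK}.

\begin{theorem}\label{Tits}
There is $h_0=h_0(d,\eps)>0$ such that the following holds. If a probability measure on $O(d)$ is supported on finitely many atoms, each of mass at least $\eps$, and these generate a group that is not virtually solvable, then its random walk entropy is at least $h_0$.
\end{theorem}

\begin{theorem}[{\cite[Theorem 1]{JPT}}]\label{Minimum}
Let $n\geq2$ and let $\mathcal V\subset\R^n$ be a compact set defined by $n'$ polynomial equations and weak inequalities. Suppose that these polynomials and a further polynomial $P$ have degree at most an even integer $D$, and integer coefficients bounded in absolute value by $N\geq2n+2n'$. If $\min_{\mathcal V}P$ is not zero, then its absolute value is at least $(2^{4-n/2}ND^n)^{-n2^nD^n}$.
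\end{theorem}

Put $C_1=kd^2+2$.

\begin{proposition}\label{PolynomialDepth}
Let $\ell$ be large and let $\mathcal P$ be a partition of the words of length $\ell$ such that $\|U(w)-U(w')\|\leq\exp(-\ell^{C_1})$ whenever $w$ and $w'$ lie in the same cell. Then $H(\mathcal P)\geq h_0\ell$.
\end{proposition}

\begin{proof}
A virtually solvable subgroup of $GL_d(\R)$ has a solvable subgroup whose index and derived length are bounded in terms of $d$; see \cite[Chapters 3 and 10]{Weh}. So all such groups satisfy a fixed non-trivial law. By the Tits alternative, no other subgroup does. Hence the tuples in $O(d)^k$ generating a group that is not virtually solvable form an open set. It contains $\mathcal I$. Cover $\mathcal I$ by finitely many subsets $\mathcal V$ of this open set, each the intersection of $O(d)^k$ with a closed Euclidean ball of rational centre and radius.

Choose such a $\mathcal V$ containing the rotation tuple of $\mu$. For a tuple $U'$, let $U'(w)$ be the product along $w$, and let
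$$P(U')=\sum_{w,w'}\|U'(w)-U'(w')\|_{\mathrm{HS}}^2,$$
the sum being over pairs in a common cell. This is an integer polynomial in $kd^2$ variables, of degree at most $2\ell$ and with coefficients $e^{O(\ell)}$. By Theorem~\ref{Minimum}, its minimum on $\mathcal V$ is either zero or at least $\exp(-O(\ell^{C_1-1}))$. Its value at the tuple of $\mu$ is at most $dk^{2\ell}\exp(-2\ell^{C_1})$. So $P(U')=0$ for some $U'\in\mathcal V$. Then $U'(w)$ is constant on cells, and $H(\mathcal P)\geq H(U'(w))\geq h_0\ell$ by Theorem~\ref{Tits}.
\end{proof}

\subsection{Matching Words}

Put $c_0=h_0/(4d+4d^2)$.

\begin{proposition}\label{Matching}
For every large $\ell$ there are an integer $i\geq0$ with $s=2^ic_0\ell\leq\ell^{C_1+1}$ and an involution $w\mapsto w^*$ of the words of length $\ell$ such that:
\begin{enumerate}[label=(\roman*)]
\item $w^*$ is a rearrangement of $w$, and $\Prob(w^*\neq w)\gg(i+1)^{-2}$;
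\item if $w^*\neq w$, then $U(w)^{-1}U(w^*)\in K'$ and
$$e^{-2s}\leq\|U(w)-U(w^*)\|\leq de^{-s},\qquad|b(w)-b(w^*)|\leq de^{-c_0\ell}.$$
\end{enumerate}
\end{proposition}

\begin{proof}
Let $s_j=2^jc_0\ell$. Let $\mathcal P_i$ be the partition that records the following data about $w$:
\begin{itemize}
\item how often each letter occurs, and the coset $U(w)K'$;
\item the grid cube of side $e^{-s_0}$ in $\R^d$ containing $b(w)$;
\item for each $j\leq i$, the grid cube of side $e^{-s_j}$ in $\R^{d^2}$ containing $U(w)$.
\end{itemize}
The group $K/K'$ has an abelian subgroup of index $[K:K^0]$, so only $\ell^{O(1)}$ cosets occur. As $|b(w)|\leq\ell$, we get
$$H(\mathcal P_0)\leq(d+d^2)c_0\ell+O(\log\ell)\leq h_0\ell/2.$$
By Proposition~\ref{PolynomialDepth}, $H(\mathcal P_i)\geq h_0\ell$ as soon as $s_i\geq\ell^{C_1}+\log d$. Since $\sum_{i\geq0}(i+1)^{-2}<2$, there is $i$ with $s_i\leq\ell^{C_1+1}$ and
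$$H(\mathcal P_{i+1}\mid\mathcal P_i)\geq\frac{h_0\ell}{4(i+1)^2}.$$
In each cell of $\mathcal P_i$, choose a maximal family of disjoint pairs $\{w,w^*\}$ with $\|U(w)-U(w^*)\|\geq e^{-s_{i+1}}$. Let the involution swap these pairs and fix all other words. By maximality, the unmatched words of a cell meet at most $2^{d^2}$ cells of $\mathcal P_{i+1}$. Hence
$$H(\mathcal P_{i+1}\mid\mathcal P_i)\leq(1+d^2)\log2+\Prob(w^*\neq w)\,\ell\log k.$$
As $i\ll\log\ell$, this proves (i), and (ii) holds by construction.
\end{proof}

\section{A Norm for which the Evolution Almost Contracts}\label{sec:norm}

Put $\kappa=1/(4C_1+4)$. In proving Theorem~\ref{MainResult}, we may assume that $A\geq64$ and $\kappa(A-1)\geq6d+2$. The functions $F_t^\infty$ associated with the Gaussian measure $N(0,\frac1{2d}I)$ satisfy $\|F_t^\infty\|_\omega\ll e^{-2t}$. Fix $C_0\geq1$ such that
\begin{equation}\label{GaussianCase}
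\|F_t^\infty\|_\omega\leq\tfrac12C_0(1+t)^{-A}\qquad\text{for all }t\geq0.
\end{equation}
From now on $T$ is large and we assume that
\begin{equation}\label{Hypothesis}
\|F_t\|_\omega\leq C_0(1+t)^{-A}\qquad\text{for }0\leq t\leq T.
\end{equation}
How large $T$ must be may depend on $\theta$, but not on $\mu$. Write $m=\log T$ and $A'=2A+d+1$. A quantity is \textbf{negligible} if it is $O(\exp(-T^c))$ for a constant $c>0$. An isometry $\gamma$ is negligible if $\|U(\gamma)-I\|+|b(\gamma)|$ is. The letter $M$ always denotes a number with $M\geq T^{-A'}$, so that negligible terms are smaller than $m^{-31}M$.

\subsection{The Weights}

Let $\omega_u(x)=e^{du}\omega(e^ux)$ and $\phi_u=\nu*\omega_u$. Let $g$ be a random word for which $\nu=\E[g\nu]$, such as a stopped word. Since our kernels are radial,
\begin{equation}\label{SelfSimilarity}
F_t=\E[gF_{t-\lambda(g)}]\quad\text{ and }\quad\phi_u=\E[g\phi_{u-\lambda(g)}].
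\end{equation}
Comparing kernels and using Lemma~\ref{SmallSteps}(i), we have for $t\geq0$
\begin{equation}\label{Pointwise}
\nu_t+|F_t|+e^{-t}(|\nabla\nu_t|+|\nabla F_t|)\ll\min\{\phi_t,\ e^{dt}e^{-|x|}\}.
\end{equation}
In the same way, $\phi_t\ll e^{dt}\omega$ and $|\nabla\phi_t|\ll e^{(d+1)t}\omega/\br x$. Also $\phi_0\asymp\omega$, and $\phi_u\asymp\phi_{u'}$ when $|u-u'|\leq1$. Translation by $y$ has norm $O(\br y^{B/2})$ for $\|\cdot\|_\omega$.

\begin{lemma}\label{Flat}
For $0\leq u\leq u'\leq T$ we have $\|\phi_u\|_\omega\ll1$ and $\|\phi_{u'}-\phi_u\|_\omega\ll(1+u)^{1-A}$.
\end{lemma}

\begin{proof}
Let $\tilde\omega$ have Fourier transform $e^{|\xi|^2/2}\widehat\omega$. It is the convolution of $\omega$ with a Schwartz function, so $|\tilde\omega|\ll\omega$. It has integral $1$, and $\phi_{u'}=\nu_{u'}*\tilde\omega_{u'}$. With $u_0=u/(2d+2)$, write
$$\phi_{u'}-\nu_{u_0}=(\nu_{u'}-\nu_{u_0})*\tilde\omega_{u'}+(\nu_{u_0}*\tilde\omega_{u'}-\nu_{u_0}).$$
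Note that $\int\omega(y)\br y^{B/2+1}\,dy<\infty$. So the first term has norm $O((1+u)^{1-A})$ by \eqref{Hypothesis}, and the second has norm $O(e^{(d+1)u_0-u'})=O(e^{-u/2})$ by \eqref{Pointwise}. This applies also with $u'=u$, which gives the second claim. The first follows because $\phi_0\asymp\omega$.
\end{proof}

We now define
$$\Phi_t=\phi_{m+t-\lceil t\rceil}+m^{-31}\omega,\qquad\|\cdot\|_t=\|\cdot\|_{\Phi_t},\qquad E(t)=\|F_t\|_t^2.$$
These norms have the following properties.
\begin{enumerate}[label=\textbf{W\arabic*}]
\item\label{W1} We have $m^{-31}\omega\leq\Phi_t\ll T^d\omega$, and $\Phi_t\asymp\Phi_{t'}$ for all $t,t'$.
\item\label{W2} For $u\geq m$, convolution with $e^{du}f(e^u\,\cdot)$ has norm $O(\int|f(y)|\br y^{B/2}dy)$ for $\|\cdot\|_t$. Indeed, $\Phi_t(x+y)\ll\br{Ty}^B\Phi_t(x)$.
\item\label{W3} A negligible isometry $\gamma$ changes $\|\cdot\|_t$ by a factor negligibly close to $1$. Indeed, $|\nabla\log\Phi_t|\ll m^{31}T^{d+1}/\br x$, while $|\gamma x-x|/\br x$ is negligible.
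\end{enumerate}

Fix $n_0$ such that the rotations of the words of length at most $n_0$ are $\delta_0$-dense in $K$. Let $v$ be an independent random word whose length is uniform in $\{0,\ldots,n_0\}$. It takes each of its values with probability $\gg1$. We take $\chi$ so small that $(n_0+1)\chi/\eps<1$ and $|b(v)|\leq1$. For an isometry $\gamma$, put
$$\overline E(t)=\E_v\,E(t-\lambda(v)),\qquad D_t(\gamma)^2=\E_v\big\|F_{t-\lambda(v)}-v^{-1}\gamma vF_{t-\lambda(v)}\big\|_{t-\lambda(v)}^2.$$
By \ref{W3}, any product $\gamma$ of $n\leq T$ negligible isometries $\gamma_i^{\pm1}$ satisfies
\begin{equation}\label{Subadditive}
D_t(\gamma)\leq2\sum_{i=1}^nD_t(\gamma_i).
\end{equation}

\subsection{The Main Inequality}

\begin{proposition}\label{Passage}
Let $a\geq T^\kappa$ be an integer with $E\leq M$ on $(a-1,a]$, and let $a+T^{\kappa/2}\leq t\leq T+1$. Let $q$ be the word stopped at level $L=t-a$, let $t_q=t-\lambda(q)$, and let $\gamma_q$ be a negligible isometry depending on $q$. Then
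$$\Big\|\E\Big[q\,\frac{F_{t_q}+\gamma_qF_{t_q}}2\Big]\Big\|_t^2\leq\E\Big[\overline E(t_q)-\tfrac14D_{t_q}(\gamma_q)^2\Big]+m^{-30}M.$$
In particular, $E(t)\leq\sup_{(a-1,a]}E+m^{-30}M$.
\end{proposition}

\begin{proof}
Put $g=qv$ and $t'=t-\lambda(g)\in(a-1,a]$. By \eqref{SelfSimilarity}, the function on the left is $\E[gZ]$, where $Z=\frac12(F_{t'}+v^{-1}\gamma_qvF_{t'})$. Let $\Psi=\E[g\Phi_{t'}]$. The Cauchy--Schwarz inequality gives $|\E[gZ]|^2\leq\Psi\,\E[g(Z^2/\Phi_{t'})]$ pointwise, so
\begin{equation}\label{CS}
\|\E[gZ]\|_t^2\leq\E\int\frac{Z^2}{\Phi_{t'}}(x)\,\frac\Psi{\Phi_t}(gx)\,dx.
\end{equation}
We have $\Phi_{t'}=\phi_{m+L-\lambda(g)}+m^{-31}\omega$ and $\omega\asymp\phi_{L-\lambda(g)}$. Hence, by \eqref{SelfSimilarity},
\begin{equation}\label{Psi}
\Psi=\phi_{m+L}+O(m^{-31}\phi_L).
\end{equation}
In particular $\Psi/\Phi_t\leq e^{O(T)}$. So by \eqref{Pointwise} the region $|x|>T^2$ contributes a negligible amount to \eqref{CS}. By the parallelogram law and \ref{W3}, $\E\|Z\|_{t'}^2$ exceeds $\E[\overline E(t_q)-\frac14D_{t_q}(\gamma_q)^2]$ by at most $m^{-31}M$. Also $\|Z\|_{t'}^2\leq2M$. It therefore suffices to prove that
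\begin{equation}\label{Loss}
\E\sup_{|x|\leq T^2}\Big(\frac\Psi{\Phi_t}(gx)-1\Big)_+\ll m^{-31}.
\end{equation}

Let $f_1=\phi_{L/2}-\phi_{m+t-\lceil t\rceil}$, $f_2=\phi_L-\phi_{L/2}$ and $f_3=\phi_{m+L}-\phi_L$. By \eqref{Psi},
\begin{equation}\label{LossPointwise}
(\Psi/\Phi_t-1)_+\ll m^{-31}+m^{31}(|f_1|+|f_2|+|f_3|)/\omega.
\end{equation}
Put $\varrho=2T^2e^{-L}\leq1$ and $f^*(z)=\sup_{|y|\leq\varrho}|f(z+y)|$. If $\widehat f$ is supported in $|\xi|\leq e^u$ with $u\geq0$, then $f=f*\psi_u$, where $\psi_u=e^{du}\psi(e^u\,\cdot)$ for a fixed Schwartz function $\psi$. Thus $f^*\leq|f|*\psi_u^*$, and
$$\|f^*\|_\omega\ll\|f\|_\omega\int\psi_u^*(y)\br y^{B/2}\,dy\ll(1+\varrho e^u)^d\|f\|_\omega.$$
For $f_1$ we take $u=L/2$, and for $f_2$ and $f_3$ we take $u=m+L\leq T$. Lemma~\ref{Flat} then gives
$$\|f_1^*\|_\omega\ll m^{1-A}\leq m^{-63},\qquad\|f_2^*\|_\omega+\|f_3^*\|_\omega\ll T^{3d}L^{1-A}\leq T^{-1}.$$
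If $|x|\leq T^2$ and $|x'|\leq1$, then $|gx-gx'|\leq\varrho$. Moreover $\phi_{L-\lambda(g)}\gg1$ on the unit ball. Therefore
$$\E\sup_{|x|\leq T^2}\frac{|f_i|}\omega(gx)\ll\E\int\frac{f_i^*}\omega(gx')\,\phi_{L-\lambda(g)}(x')\,dx'=\int\frac{f_i^*\phi_L}\omega\leq\|f_i^*\|_\omega\|\phi_L\|_\omega.$$
Since $\|\phi_L\|_\omega\ll1$, this and \eqref{LossPointwise} give \eqref{Loss}. For the last assertion, take every $\gamma_q$ to be the identity.
\end{proof}

\section{From Almost Invariance to Decay}\label{sec:decay}

Given $t\geq T^\kappa$, let $t_*\in(t-1,t]$ be the smallest value of $t-\lambda(v)$. By \eqref{FourierF}, $F_{t_*}$ is a bounded multiple of the convolution of $F_{t-\lambda(v)}$ with a centred isotropic Gaussian measure of variance at most $e^{-2t_*}$. This convolution commutes with isometries. So \ref{W1} and \ref{W2} give
\begin{equation}\label{Transfer}
\|F_{t_*}-v^{-1}\gamma vF_{t_*}\|_{t_*}\ll D_t(\gamma)\qquad\text{for every value of }v.
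\end{equation}
The value $t_*$ has probability $\gg1$. Hence, if $E\leq M$ on $(t-1,t]$, then
\begin{equation}\label{Lowest}
M-\overline E(t)\gg M-E(t_*).
\end{equation}

\subsection{Translations at the Scale of the Wavelength}

\begin{lemma}\label{Wavelength}
There is a constant $C_2$ such that the following holds for every $c>0$. Let $2T^\kappa\leq t\leq T$ and suppose that $E\leq M$ on $[t-C_2,t+1]$. Let $\gamma$ be an isometry such that $e^t\|U(\gamma)-I\|$ is negligible and $c\leq e^t|b(\gamma)|\leq e^{-C_2}$. Then
$$M-\overline E(t)+D_t(\gamma)^2\gg_cM.$$
\end{lemma}

\begin{proof}
Write $F=F_{t_*}$ and $z_v=\rho(v)^{-1}U(v)^{-1}b(\gamma)$. The map $v^{-1}\gamma v$ differs from translation by $z_v$ by $O(\|U(\gamma)-I\|\br x)$. By \eqref{Pointwise} and Lemma~\ref{Flat}, $\|\br x\nabla F\|_\omega\ll T^2e^t$. So \eqref{Transfer} gives, up to a negligible term,
\begin{equation}\label{TranslationInvariance}
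\|F-F(\cdot-z_v)\|_{t_*}\ll D_t(\gamma)\qquad\text{for every value of }v.
\end{equation}
Let $Y=e^{C_2-2}$, and let $\zeta$ be a smooth radial function equal to $1$ on $|\xi|\leq1$ and to $0$ on $|\xi|\geq2$. Split $F=F^{\mathrm{lo}}+F^{\mathrm{mid}}+F^{\mathrm{hi}}$, where the first and last parts are given by the Fourier multipliers $\zeta(Ye^{-t_*}\xi)$ and $1-\zeta(Y^{-1}e^{-t_*}\xi)$.

By \eqref{FourierF}, $F^{\mathrm{lo}}$ is obtained from $Y^{-2}F_{t_*-\log Y}$ by the multiplier $\zeta(\xi')e^{(1-Y^{-2})|\xi'|^2/2}$, where $\xi'=Ye^{-t_*}\xi$. These functions of $\xi'$ are bounded in Schwartz space. Similarly, $F^{\mathrm{hi}}$ is obtained from $e^2F_{t_*+1}$ by the multiplier $(1-\zeta(\xi'/Y))e^{-(1-e^{-2})|\xi'|^2/2}$, where now $\xi'=e^{-t_*}\xi$. This tends to zero in Schwartz space as $Y\to\infty$. By \ref{W1} and \ref{W2}, we can fix $C_2$ so that
$$\|F^{\mathrm{lo}}\|_{t_*}+\|F^{\mathrm{hi}}\|_{t_*}\leq\tfrac12\sqrt M.$$

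The multiplier $\zeta_{\mathrm{mid}}$ defining $F^{\mathrm{mid}}$ is supported where $Y^{-1}\leq e^{-t_*}|\xi|\leq2Y$. On this set $|\xi\cdot z_v|\leq1$. So the function $N(\xi)=\sum_v|1-e^{-i\xi\cdot z_v}|^2$ is $\gg_c1$ there, by \eqref{Spanning}. We have
$$\widehat{F^{\mathrm{mid}}}=\sum_v\frac{\zeta_{\mathrm{mid}}(\xi)(1-e^{i\xi\cdot z_v})}{N(\xi)}\cdot(1-e^{-i\xi\cdot z_v})\widehat F.$$
As functions of $e^{-t_*}\xi$, the fractions are bounded in Schwartz space. By \ref{W2} and \eqref{TranslationInvariance}, $\|F^{\mathrm{mid}}\|_{t_*}\ll_cD_t(\gamma)$ up to a negligible term. Hence $E(t_*)\leq\frac23M+O_c(D_t(\gamma)^2)$, and \eqref{Lowest} concludes the proof.
\end{proof}

\subsection{Isometries Far Above the Wavelength}

The next proposition is the heart of the proof. The isometry $h$ may move points by as many as $e^{8s}$ wavelengths, and no arithmetic information about it is available.

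\begin{proposition}\label{Control}
There is $c_1>0$ such that the following holds. Let $s\geq T^\kappa$ and $20s\leq t\leq T$, and suppose that $E\leq M$ on $[t-7s,t]$. Let $h$ be an isometry with $U(h)\in K'$ and
$$\|U(h)-I\|=e^{-\sigma},\qquad t-5s\leq\sigma\leq t-s,\qquad|b(h)|\leq e^{3s-\sigma}.$$
Then $\|\frac12(F_t+hF_t)\|_t^2\leq(1-c_1)M$.
\end{proposition}

\begin{proof}
Let $a=\lfloor\sigma-s\rfloor$, and let $q$ be the word stopped at level $L=t-a\leq6s+1$. Put $\gamma_q=q^{-1}hq$ if $|b(q)|\leq T^2$, and let $\gamma_q$ be the identity otherwise. In the first case,
\begin{equation}\label{ConjugateTranslation}
b(\gamma_q)=\rho(q)^{-1}U(q)^{-1}\big((U(h)-I)b(q)+b(h)\big).
\end{equation}
Thus $\|U(\gamma_q)-I\|\leq e^{-\sigma}$ and $|b(\gamma_q)|\leq e^{10s-\sigma}$. As $\sigma\geq15s$, the isometries $\gamma_q$ are negligible.

The words with $|b(q)|>T^2$ contribute a negligible amount to $F_t=\E[qF_{t_q}]$. This follows from Lemma~\ref{SmallSteps}(i) and the bound $\|qF\|_\omega\ll e^{dT}\br{b(q)}^{B/2}\|F\|_\omega$. So $\frac12(F_t+hF_t)$ is negligibly close to the function in Proposition~\ref{Passage}, and it suffices to show that
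\begin{equation}\label{Goal}
\E\big[M-\overline E(t_q)+D_{t_q}(\gamma_q)^2\big]\gg M.
\end{equation}
Note that $M-\overline E(t_q)\geq0$ for every $q$.

\smallskip
\emph{Rearranging subwords.} Write $U(h)=e^\alpha$ with $\alpha\in\fs$ and $\|\alpha\|\asymp e^{-\sigma}$. By Lemma~\ref{SmallSteps}(i), we can fix $R\geq1$ such that $\Prob(|b(q_\tau)|\leq R)\geq\frac12$ for every finite stopping time $\tau$. Let $C_3$ be a constant to be chosen, and split
$$q=q'w_1\cdots w_rq''.$$
Here $q'$ is stopped at level $t-\sigma+C_3$, and the lengths of the $w_i$ are those given by Lemma~\ref{Survives} for $U(q')^{-1}\alpha U(q')$. This is possible because $\lambda(w_i)\leq3/\eps$ and $L\geq t-\sigma+s$. For a permutation $\varsigma$, let
$$q^\varsigma=q'w_{\varsigma(1)}\cdots w_{\varsigma(r)}q''.$$
Each map $q\mapsto q^\varsigma$ permutes the stopped words and preserves their probabilities and the value of $t_q$.

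Let $\mathcal E$ be the event that $|b(q')|\leq R$, that the conclusion of Lemma~\ref{Survives} holds, and that $|b(q'')|\leq R$. By the strong Markov property, $\Prob(\mathcal E)\gg1$. On $\mathcal E$ we have $|b(q^\varsigma)|\ll1$ for all $\varsigma$. Define, with the factors in any fixed order,
$$\gamma=\prod_\varsigma(\gamma_{q^\varsigma})^{\sgn\varsigma}.$$
By \eqref{Subadditive},
\begin{equation}\label{Rearranged}
\E\,D_{t_q}(\gamma)^2\ll\E\,D_{t_q}(\gamma_q)^2.
\end{equation}

\smallskip
\emph{The size of $\gamma$ on $\mathcal E$.} We have $\|U(\gamma)-I\|\ll e^{-\sigma}$ and $t_q\leq\sigma-s$, so $e^{t_q}\|U(\gamma)-I\|$ is negligible. Next,
$$b(\gamma)=\sum_\varsigma\sgn(\varsigma)\,b(\gamma_{q^\varsigma})+O(e^{10s-2\sigma}).$$
Replacing $U(h)-I$ by $\alpha$ in \eqref{ConjugateTranslation} causes an error of at most the same size. These errors are negligible multiples of $e^{-a}$. Up to them, $b(\gamma)$ is the second component of
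$$\sum_\varsigma\sgn(\varsigma)\,\pi(q^\varsigma)(\alpha,b(h))=\pi(q'')\,\Pi(w_1,\ldots,w_r)\,\pi(q')(\alpha,b(h)).$$
By \eqref{Cancellation}, the second component of $\pi(q')(\alpha,b(h))$ has no effect on this expression. So the expression equals $\pi(q'')(\alpha',\beta')$, with $(\alpha',\beta')$ as in Lemma~\ref{Survives}. Its second component has length
$$e^{\lambda(q'')}|\alpha'b(q'')+\beta'|\asymp e^{\lambda(q'')-\sigma}\asymp e^{-a-C_3},$$
since $|b(q'')|\leq R$ and $\lambda(q'')=\sigma-a-C_3+O(1)$. The implied constants do not depend on $C_3$. We fix $C_3$ so large that $1\ll e^{t_q}|b(\gamma)|\leq e^{-C_2}$.

Lemma~\ref{Wavelength} now gives $M-\overline E(t_q)+D_{t_q}(\gamma)^2\gg M$ on $\mathcal E$. Together with \eqref{Rearranged}, this proves \eqref{Goal}.
\end{proof}

Commutators allow us to apply this at many different times, starting from a single isometry.

\begin{corollary}\label{Rigidity}
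There is $c_2\in(0,1)$ such that the following holds. Let $s\geq T^\kappa$, $1\leq J\leq m^3$ and $21s\leq t\leq\min\{40Js,T\}$, and suppose that $E\leq M$ on $[t-8s,t]$. Let $\gamma$ be a negligible isometry with $U(\gamma)\in K'$ and $e^{-2s}\leq\|U(\gamma)-I\|\leq de^{-s}$. Then
$$\overline E(t)\leq(1-c_2)M+O\big(J^4D_t(\gamma)^2\big).$$
\end{corollary}

\begin{proof}
Write $U(\gamma)=e^\alpha$ with $\alpha\in\fs$ and $\|\alpha\|=e^{-\sigma_0}$, so that $s-O(1)\leq\sigma_0\leq2s$. Choose an integer $j\ll J$ with $t_*-\frac92s\leq j\sigma_0\leq t_*-2s$. Apply Lemma~\ref{Commutators} to the isometries $v^{-1}\gamma v$. As $j\ll m^3$ is much smaller than $s$, the resulting $h$ satisfies the hypotheses of Proposition~\ref{Control} at time $t_*$. By \eqref{Transfer} and \ref{W3}, $\|F_{t_*}-hF_{t_*}\|_{t_*}\ll J^2D_t(\gamma)$. Hence
$$E(t_*)^{1/2}\leq((1-c_1)M)^{1/2}+O(J^2D_t(\gamma)).$$
So $E(t_*)\leq(1-c_1/2)M+O(J^4D_t(\gamma)^2)$, and \eqref{Lowest} gives the claim.
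\end{proof}

\section{Conclusion of Proof of Theorem~\ref{MainResult}}\label{sec:conclusion}

For $x\leq T$, let $M(x)=\sup\{E(t):x\leq t\leq T+1\}$. Put $\Lambda=(A'+1)/\kappa$. We now choose the small constant $\theta\in(0,c_0/2)$, and we require that $\chi\leq\eps\theta/4$.

\begin{proposition}\label{Level}
The following holds if $\theta$ is small enough and $T$ is large. Suppose that $M(T)\geq T^{-A'}$. Then for every $x\in[T^\kappa,T^{2\kappa}]$ there is $y\in[2x,T]$ with
$$M(y)\leq(x/y)^\Lambda M(x).$$
\end{proposition}

\begin{proof}
Apply Proposition~\ref{Matching} with $\ell=\lceil x/c_0\rceil$. We obtain $s=2^ic_0\ell$ with $x\leq s\ll T^{1/2}$. Put
$$Q=\min\{s/(\theta\ell),\ m^{20}\}\quad\text{ and }\quad J=\lfloor Q^{1/8}\rfloor.$$
For large $T$ we have $Q\geq c_0/\theta$, so $Q$ is as large as we wish. Either $Q\gg2^i$, or $Q=m^{20}$ and $i\ll m$. In both cases
\begin{equation}\label{MatchedProbability}
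\Prob(w^*\neq w)\gg Q^{-1/4}.
\end{equation}
We claim that for each integer $1\leq j\leq J$,
\begin{equation}\label{Unit}
M(20(j+1)s)\leq(1-c_2/4)\,M(20js).
\end{equation}

Write $M=M(20js)\geq T^{-A'}$. For integers $0\leq n\leq Q$, let
$$a_n=\lceil(20j+10)s\rceil+n\lfloor\theta\ell\rfloor\quad\text{ and }\quad M_n=\max\Big\{\sup_{(a_n-1,a_n]}E,\ (1-c_2/2)M\Big\}.$$
Then $a_n\leq(20j+12)s$ and $M_0\leq M$.

Let $t\in(a_{n+1}-1,a_{n+1}]$, and let $q$ be the word stopped at level $t-a_n$. Since $\ell\chi/\eps\leq\theta\ell/4$, we can write $q=wq'$ with $w$ of length $\ell$. Put $q^*=w^*q'$ if $|b(q')|\leq T$, and $q^*=q$ otherwise. This is an involution of the stopped words that preserves their probabilities and $\lambda$. By \eqref{MatchedProbability} and Lemma~\ref{SmallSteps}(i), $\Prob(q^*\neq q)\gg Q^{-1/4}$.

The map $\gamma_q=q^{-1}q^*$ is an isometry with
$$|b(\gamma_q)|\leq e^{\theta\ell+1}(de^{-c_0\ell}+dTe^{-s}),$$
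so it is negligible. When $q^*\neq q$, its rotation is conjugate in $K$ to $U(w)^{-1}U(w^*)$, and Corollary~\ref{Rigidity} applies at time $t_q$. It gives $M_n-\overline E(t_q)+O(J^4D_{t_q}(\gamma_q)^2)\geq c_2M/2$. Since $\overline E(t_q)\leq M_n$ for every $q$, we deduce that
$$\E\big[M_n-\overline E(t_q)+\tfrac14D_{t_q}(\gamma_q)^2\big]\gg Q^{-1/4}J^{-4}M\geq Q^{-3/4}M.$$
On the other hand, $F_t=\E[qF_{t_q}]=\E[q^*F_{t_q}]$, so $F_t$ is the function in Proposition~\ref{Passage}. As $m^{-30}\leq Q^{-3/2}$ and $Q$ is large, that proposition yields $E(t)\leq M_n-cQ^{-3/4}M$. Therefore
$$M_{n+1}\leq\max\{M_n-cQ^{-3/4}M,\ (1-c_2/2)M\}.$$
After $\lfloor Q\rfloor$ steps we reach $M_{\lfloor Q\rfloor}=(1-c_2/2)M$. The last assertion of Proposition~\ref{Passage}, with $a=a_{\lfloor Q\rfloor}$, now gives \eqref{Unit}.

Let $y=20(J+1)s\leq T$. By \eqref{Unit}, $M(y)\leq e^{-c_2J/4}M(x)$. If $Q=m^{20}$, then $e^{-c_2J/4}\leq T^{-\Lambda}\leq(x/y)^\Lambda$ for large $T$. Otherwise $y/x\ll2^iJ\ll Q^2$, and $c_2J/4\geq\Lambda\log(y/x)$ provided that $\theta$ is small enough.
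\end{proof}

\begin{proof}[Proof of Theorem~\ref{MainResult}]
Fix $\theta$ as in Proposition~\ref{Level}. We first show that there is $T_0$, independent of $\mu$, such that for $T\geq T_0$ the bound \eqref{Hypothesis} extends from $[0,T]$ to $[0,T+1]$.

By \eqref{Hypothesis} and \ref{W1}, $E\leq C_0^2m^{31}$ on $[0,T]$. Proposition~\ref{Passage} with $a=\lceil T^\kappa\rceil$ then gives $M(T^\kappa)\ll m^{31}$. Suppose that $M(T)\geq T^{-A'}$. Apply Proposition~\ref{Level} repeatedly, starting from $x=T^\kappa$, until we first reach some $y>T^{2\kappa}$. Then
$$M(T)\leq M(y)\leq T^{-\kappa\Lambda}M(T^\kappa)\ll m^{31}T^{-A'-1},$$
which is a contradiction for large $T$. Hence $M(T)<T^{-A'}$. For $t\in[T,T+1]$, property \ref{W1} gives
$$\|F_t\|_\omega^2\ll T^dE(t)\leq T^{-2A-1}.$$
For large $T$ this implies $\|F_t\|_\omega\leq C_0(1+t)^{-A}$, as claimed.

It remains to check \eqref{Hypothesis} for $T=T_0$. By Lemma~\ref{SmallSteps}(ii), \eqref{Pointwise} and dominated convergence,
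$$\sup_{0\leq t\leq T_0}\|F_t-F_t^\infty\|_\omega\to0\qquad\text{as }\chi\to0,$$
uniformly over admissible measures. By \eqref{GaussianCase}, the bound \eqref{Hypothesis} holds for $T=T_0$ once $\chi$ is small enough. The theorem follows by induction.
\end{proof}

\section{Construction of Examples}\label{sec:examples}

If the $g_i$ have a common fixed point, then $\nu$ is a point mass. We assume below that they do not.

\begin{proof}[Proof of Corollary~\ref{OpenCorollary}]
For $d\geq3$, the pairs generating a dense subgroup of $SO(d)$ form a non-empty open set \cite{Fie}. Some pair of words in $U_1,\ldots,U_k$ lies in this set, and it stays there when the $U_i$ are perturbed. So $(U_1,\ldots,U_k)$ has a compact neighbourhood $\mathcal I$ consisting of tuples that generate dense subgroups. Apply Theorem~\ref{MainTheorem} with $K=SO(d)$ and $\eps=\frac12\min_ip_i$, and take $\tilde\rho=e^{-c}$.
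\end{proof}

\begin{proof}[Proof of Corollary~\ref{ThreeCorollary}]
Let $K$ be the closure of the group generated by the $U_i$. As $K$ is infinite, $K^0$ is either a circle or $SO(3)$. The axis of a circle would be $K$-invariant, so $K^0=SO(3)$ and Theorem~\ref{MainTheorem} applies.
\end{proof}

Finally, consider \eqref{Example}. The only proper non-zero invariant subspaces of $R_i$ are its axis and the orthogonal plane, so $R_1$ and $R_2$ generate an irreducible group. A finite irreducible subgroup of $SO(3)$ has no element of order greater than $5$, and so contains no rotation by an angle in $[\frac12,1]$. Hence $R_1$ and $R_2$ generate a dense subgroup of $SO(3)$ for all $\vartheta_1,\vartheta_2\in[\frac12,1]$. These pairs form a compact set, and $g_1$ and $g_2$ have no common fixed point. The claim made in the introduction now follows from Theorem~\ref{MainTheorem}.

\begin{thebibliography}{ARW26}

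\bibitem[ARW26]{ARW} A. Algom, F. Rodriguez Hertz and Z. Wang, \emph{Smooth projections of self-similar measures}, arXiv:2607.15635.

\bibitem[AL50]{AL} S. A. Amitsur and J. Levitzki, \emph{Minimal identities for algebras}, Proc. Amer. Math. Soc. \textbf{1} (1950).

\bibitem[BdS16]{BdS} Y. Benoist and N. de Saxc\'e, \emph{A spectral gap theorem in simple Lie groups}, Invent. Math. \textbf{205} (2016).

\bibitem[BG08]{BG} J. Bourgain and A. Gamburd, \emph{On the spectral gap for finitely-generated subgroups of $SU(2)$}, Invent. Math. \textbf{171} (2008).

\bibitem[Bre08]{Bre} E. Breuillard, \emph{A strong Tits alternative}, arXiv:0804.1395.

\bibitem[BV19]{BV} E. Breuillard and P. P. Varj\'u, \emph{On the dimension of Bernoulli convolutions}, Ann. Probab. \textbf{47} (2019).

\bibitem[Dol02]{Dol} D. Dolgopyat, \emph{On mixing properties of compact group extensions of hyperbolic systems}, Israel J. Math. \textbf{130} (2002).

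\bibitem[Fie99]{Fie} M. Field, \emph{Generating sets for compact semisimple Lie groups}, Proc. Amer. Math. Soc. \textbf{127} (1999).

\bibitem[Hoc14]{Hoc} M. Hochman, \emph{On self-similar sets with overlaps and inverse theorems for entropy}, Ann. of Math. \textbf{180} (2014).

\bibitem[HS17]{HS} M. Hochman and B. Solomyak, \emph{On the dimension of Furstenberg measure for $SL_2(\R)$ random matrix products}, Invent. Math. \textbf{210} (2017).

\bibitem[JPT13]{JPT} G. Jeronimo, D. Perrucci and E. Tsigaridas, \emph{On the minimum of a polynomial function on a basic closed semialgebraic set and applications}, SIAM J. Optim. \textbf{23} (2013); arXiv:1112.0544.

\bibitem[JS26]{JS} X. Jin and T. Sahlsten, \emph{Absolute continuity of projections and dimension conservation for self-similar sets and measures}, arXiv:2609.29301.

\bibitem[KK24]{KK} S. Kittle and C. Kogler, \emph{On absolute continuity of inhomogeneous and contracting on average self-similar measures}, arXiv:2409.18936.

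\bibitem[KK26a]{KKExact} S. Kittle and C. Kogler, \emph{The exact overlaps conjecture for self-similar measures on the real line}, arXiv:2610.10511.

\bibitem[KK26b]{KKLp} S. Kittle and C. Kogler, \emph{On $L^p$ density of self-similar measures and Bernoulli convolutions}, arXiv:2611.17277.

\bibitem[LV16]{LV} E. Lindenstrauss and P. P. Varj\'u, \emph{Random walks in the group of Euclidean isometries and self-similar measures}, Duke Math. J. \textbf{165} (2016).

\bibitem[Ope26a]{OAIa} OpenAI, \emph{The entropy-rate dimension formula for self-similar measures on the line}, preprint (2026), github.com/openai/math.

\bibitem[Ope26b]{OAIb} OpenAI, \emph{Arithmetic classification and non-Pisot singularity for Bernoulli convolutions}, preprint (2026), github.com/openai/math.

\bibitem[PS26]{PS} O. Pikhurko and K. Sakamoto, \emph{A zero-one law for the spectral gap property of pairs in $SU(2)$}, arXiv:2603.17869.

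\bibitem[SSS18]{SSS} S. Saglietti, P. Shmerkin and B. Solomyak, \emph{Absolute continuity of non-homogeneous self-similar measures}, Adv. Math. \textbf{335} (2018).

\bibitem[Shm14]{Shm} P. Shmerkin, \emph{On the exceptional set for absolute continuity of Bernoulli convolutions}, Geom. Funct. Anal. \textbf{24} (2014).

\bibitem[Sol95]{Sol} B. Solomyak, \emph{On the random series $\sum\pm\lambda^n$ (an Erd\H{o}s problem)}, Ann. of Math. \textbf{142} (1995).

\bibitem[Var13]{Var13} P. P. Varj\'u, \emph{Random walks in compact groups}, Doc. Math. \textbf{18} (2013).

\bibitem[Var19]{Var19} P. P. Varj\'u, \emph{Absolute continuity of Bernoulli convolutions for algebraic parameters}, J. Amer. Math. Soc. \textbf{32} (2019).

\bibitem[Weh73]{Weh} B. A. F. Wehrfritz, \emph{Infinite linear groups}, Springer, 1973.

\end{thebibliography}

\end{document}
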